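\documentclass{llncs}
\usepackage{amsmath,amssymb,algorithmic}
\usepackage[ruled]{algorithm2e}
\newcommand{\CC}{\textsf{Correlation Clustering}}
\newcommand{\MMD}{\textsf{Min Max Disagreements}}
\newcommand{\MLD}{\textsf{Min Local Disagreements}}
\newcommand{\MMST}{\textsf{Min Max $s$--$t$ Cut}}
\newcommand{\MMMW}{\textsf{Min Max Multiway Cut}}
\newcommand{\MMM}{\textsf{Min Max Multicut}}
\newcommand{\LC}{\textsf{Label Cover}}
\newcommand{\dis}{\mathrm{disagree}}
\newcommand{\Ball}{\mathrm{Ball}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\Split}{\textsc{Split}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cZ}{\mathcal{Z}}
\begin{document}
\title{Below the Square Root: Local Guarantees for\\ Cuts and Clustering in General Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
In \MMD{} one clusters a graph with $+$ and $-$ edges so as to minimize the largest weight of misclassified edges at a single node. A basic special case is \MMST. On general graphs, the best known approximation for both has been the $O(\sqrt n)$ of Charikar, Gupta and Schwartz, and the best known hardness factor has been $2-\varepsilon$. We prove the following: $(1)$ a polynomial time $O(n^\varepsilon)$-approximation for every $\varepsilon>0$, which extends to every $\ell_q$ norm of the disagreements, $(2)$ an $O(\log^3 n\,(\log\log n)^2)$-approximation in time $n^{O(\log n)}$, and $(3)$ NP-hardness of approximation within $(\log n)^{c}$ for some $c>0$, and within $\Omega(\sqrt{\log n/\log\log n})$ under quasi-polynomial reductions. Thus, unless NP has quasi-polynomial time algorithms, the best ratio attainable in quasi-polynomial time is $(\log n)^{\Theta(1)}$.
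\end{abstract}

\section{Introduction}
An instance of \CC{} \cite{BBC} is an undirected graph $G=(V,E)$ on $n$ nodes with non-negative edge weights $c_{u,v}$, whose edges are divided into $E^+$ and $E^-$. A clustering, that is, a partition of $V$, misclassifies a $+$ edge if it separates its endpoints, and a $-$ edge if it does not. The total misclassified weight can be minimized within a factor of $O(\log n)$ \cite{CGW,DEFI}. A small total, however, gives no protection to an individual node. Puleo and Milenkovic \cite{PM} therefore proposed objectives that measure the error node by node.

\medskip
\noindent{\bf Local Minimization of Disagreements and Graph Cuts:}
Let $\dis_{\cC}(u)$ be the weight of the edges at $u$ that the clustering $\cC$ misclassifies. \MMD{} asks for a clustering minimizing $\max_u\dis_{\cC}(u)$. Other functions of the vector $\dis_{\cC}(V)$, such as its $\ell_q$ norm, give the family \MLD. If all edges are $+$ and given terminals must be separated, we obtain \MMST, \MMMW{} and \MMM{} \cite{CGS}. For example, an unweighted instance of \MMST{} has value at most $1$ exactly when some matching forms an $s$--$t$ cut.

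For unweighted complete graphs, the ratio for \MMD{} has dropped from $48$ to $7$, $5$, $4$ and $3$ \cite{PM,CGS,KMZ,HIA,CRS}. For general graphs, Charikar, Gupta and Schwartz \cite{CGS} gave an $O(\sqrt n)$-approximation, and showed that the natural LP and SDP have integrality gap $n/2$. Kalhan, Makarychev and Zhou \cite{KMZ} gave an $\widetilde O(n^{1/2-1/(2q)})$-approximation for the $\ell_q$ norm and a nearly matching gap for their relaxation. They also proved that \MMST{} is NP-hard to approximate within $2-\varepsilon$. A recent account \cite{RSDON} still lists $O(\sqrt n)$ and $2-\varepsilon$ as the best known bounds.

\medskip
\noindent{\bf Our Results:}
Our main result trades running time against the approximation ratio. All our algorithms are deterministic, and we suppress polynomial dependence on the bit length of the weights.

\begin{theorem}\label{thm:main}
For every integer $r\ge1$, \MMD{} on general weighted graphs can be approximated in time $n^{O(r)}$ within a factor of
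\[ O\big(r\cdot n^{2/r}\log^2 n\,(\log\log n)^2\big). \]
In particular, it has a polynomial time $O(n^\varepsilon)$-approximation for every fixed $\varepsilon>0$, and an $O(\log^3 n\,(\log\log n)^2)$-approximation in time $n^{O(\log n)}$. The same holds for \MMST, \MMMW{} and \MMM.
\end{theorem}

\noindent The algorithm also removes the fixed polynomial loss for the other $\ell_q$ norms.

\begin{theorem}\label{thm:lq}
For every fixed rational $q\ge1$ and $\varepsilon>0$, \MLD{} with the $\ell_q$ norm has a polynomial time $O(n^\varepsilon)$-approximation on general weighted graphs.
\end{theorem}

\noindent Finally, a polylogarithmic loss cannot be avoided. Write $\mathrm{QP}=\mathrm{DTIME}(2^{\mathrm{polylog}\,n})$.

\begin{theorem}\label{thm:hard}
There is a constant $c>0$ such that, for unweighted \MMST:
\begin{enumerate}
\item It is NP-hard to distinguish value at most $1$ from value greater than $(\log n)^c$.
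\item Unless $\mathrm{NP}\subseteq\mathrm{QP}$, no quasi-polynomial time algorithm distinguishes value at most $1$ from value greater than $c\sqrt{\log n/\log\log n}$.
\end{enumerate}
Both statements also hold for \MMD{} on general weighted graphs.
\end{theorem}

\begin{table}[t]
\caption{Bounds for general graphs.}\label{tab}
\centering\footnotesize
\begin{tabular}{|c|c|c|c|}
\hline
{\bf Objective}&{\bf Bound}&{\bf This Work}&{\bf Previous Work}\\\hline
max&polynomial time&$O(n^\varepsilon)$&$O(\sqrt n)$ \cite{CGS}\\\hline
max&quasi-polynomial time&$(\log n)^{3+o(1)}$&$O(\sqrt n)$ \cite{CGS}\\\hline
$\ell_q$, $q>1$&polynomial time&$O(n^\varepsilon)$&$\widetilde O(n^{1/2-1/(2q)})$ \cite{KMZ}\\\hline
max&NP-hardness&$(\log n)^c$&$2-\varepsilon$ \cite{KMZ}\\\hline
max&hardness if $\mathrm{NP}\not\subseteq\mathrm{QP}$&$(\log n)^{1/2-o(1)}$&$2-\varepsilon$ \cite{KMZ}\\\hline
\end{tabular}
\end{table}

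\noindent Table~\ref{tab} compares these bounds with earlier ones. Two questions remain open. We do not obtain a polylogarithmic ratio, or even $n^{o(1)}$, in \emph{polynomial} time. In quasi-polynomial time, we locate the exponent of $\log n$ only between $1/2$ and $3$.

\medskip
\noindent{\bf Approach and Techniques:}
When an LP metric is cut at some radius, the LP pays for the long edges that are cut. The trouble comes from short edges, which lie in a thin layer around the boundary. The algorithms of \cite{CGS,KMZ} choose a layer with few nodes and bound the number of cut edges at a node by the size of that layer. Balancing thickness against size gives $\sqrt n$.

We also choose a thin, light layer, but we then cluster it \emph{recursively} and let the cut run between the resulting clusters. Reusing the same metric inside the layer would achieve nothing. So before separating two nodes we \emph{condition} a lifted LP solution on their being separated. The conditioned metric has three useful properties. It puts the two nodes at distance $1$. It is again feasible, so the fractional cost does not grow with the depth of the recursion. And it is dominated by a multiple of the old metric, so one budget pays for the long edges of all the cuts made in a call. The cost of a node is then governed by the number of recursive calls that contain it. We control this number by increasing the weight of a node whenever it falls in a layer.

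The relaxation is a lift-and-project system in the style of \cite{SA,BCC}. Such systems were applied to the global objective on complete graphs in \cite{CLN}, and they give a similar tradeoff between time and ratio for directed Steiner tree \cite{Rot}. We choose radii by region growing \cite{GVY}, with Seymour's refinement \cite{Sey}.

For hardness, we observe that a cheap cut can be forced to behave like a Boolean function of low block sensitivity. We decode such a function using Nisan's argument for small certificates \cite{Nis}, in the spirit of the reduction of \cite{AGH}. To keep the instance small, we replace the long code by its restriction to unions of a few intervals.

\medskip
\noindent{\bf Paper Organization:}
Section~\ref{sec:alg} presents the algorithm and proves Theorem~\ref{thm:main}. Section~\ref{sec:hard} presents the reduction and proves Theorem~\ref{thm:hard}. The appendices contain the proofs of the lemmas and of Theorem~\ref{thm:lq}.

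\section{Preliminaries}
We assume that $n\ge2$ and, after scaling, that the edge weights are integers. Logarithms are to base $2$. A \emph{metric} is a symmetric function $d:V\times V\to[0,1]$ that vanishes on the diagonal and obeys the triangle inequality. Its fractional disagreement at $u$ is
\[ D_d(u)=\sum_{v:(u,v)\in E^+}c_{u,v}\,d(u,v)+\sum_{v:(u,v)\in E^-}c_{u,v}\,(1-d(u,v)). \]
A clustering $\cC$ defines the $0/1$ metric that indicates separated pairs, and for this metric $D_d=\dis_{\cC}$.

A \LC{} instance consists of a bipartite multigraph $(U,W,F)$ with no isolated vertices, a set $\Sigma_x$ of at most $M$ labels for each vertex $x$, where $M\ge2$, and a map $\pi_f:\Sigma_u\to\Sigma_v$ for each edge $f=(u,v)\in F$. A labeling $\sigma$ satisfies $f$ if $\pi_f(\sigma(u))=\sigma(v)$. The value of the instance is the largest fraction of edges that one labeling satisfies. We use the following known result.

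\begin{theorem}\label{thm:pcp}
For $\delta=\delta(N)\in(0,1/2)$, a 3SAT formula of size $N$ can be reduced to a \LC{} instance that has value $1$ if the formula is satisfiable and value at most $\delta$ otherwise. The reduction takes time $\mathrm{poly}(N,|F|,M)$ and can achieve either of the following:
\begin{enumerate}
\item[(a)] $|F|\le\mathrm{poly}(N,1/\delta)$ and $\log M\le\mathrm{poly}(1/\delta)$ {\rm\cite{MR}}.
\item[(b)] $|F|\le N^{O(\log(1/\delta))}$ and $M\le\mathrm{poly}(1/\delta)$ {\rm\cite{ALMSS,Raz}}.
\end{enumerate}
\end{theorem}

\section{Local Minimization of Disagreements and Graph Cuts}\label{sec:alg}
For $\lambda\ge0$, let $P$ be the polytope of metrics $d$ with $D_d(u)\le\lambda$ for all $u\in V$. This is the relaxation of \cite{CGS}, and we lift it $r$ times.

For every sequence $\alpha=(e_1,\ldots,e_j)$ of pairs of nodes, with length $|\alpha|=j\le r$, we introduce a scalar $p_\alpha\ge0$ and a vector $y_\alpha$ indexed by pairs of nodes. Think of $p_\alpha$ as the probability that all pairs in $\alpha$ are separated, and of $y_\alpha(e)$ as the probability that $e$ is separated too. Let $\alpha e$ denote $\alpha$ followed by $e$. The constraints are $p_\emptyset=1$ and
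\begin{equation}\label{lp}
\begin{aligned}
&y_\alpha\in p_\alpha\cdot P&&\text{for }|\alpha|\le r,\\
&y_{\alpha e}(e)=p_{\alpha e}=y_\alpha(e),\qquad y_{\alpha e}\le y_\alpha\quad&&\text{for }|\alpha|<r\text{ and every pair }e.
\end{aligned}
\end{equation}
The first line means that $y_\alpha$ obeys the inequalities of $P$ with their constant terms multiplied by $p_\alpha$. Thus (\ref{lp}) is a linear program of size $n^{O(r)}$. Given a solution, put $d_\alpha=y_\alpha/p_\alpha\in P$ whenever $p_\alpha>0$. The next lemma, proved in Appendix~\ref{app:lp}, contains all that we need from the lifting.

\begin{lemma}\label{lem:lp}
If some clustering has value at most $\lambda$, then (\ref{lp}) is feasible. In every solution, if $|\alpha|<r$, $p_\alpha>0$ and $d_\alpha(e)>0$, then $p_{\alpha e}>0$ and
\[ d_{\alpha e}(e)=1,\qquad d_\alpha(e)\cdot d_{\alpha e}\le d_\alpha. \]
\end{lemma}

\subsection{Min Max Disagreements on General Weighted Graphs}
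The algorithm has two phases and uses the parameters
\[ \ell=\lceil\log 2n\rceil,\qquad \beta=\lceil(2n)^{1/r}\rceil\ge2,\qquad L=16\beta\ell\lceil\log\ell\rceil,\qquad \rho=\frac1{6(L+1)}. \]

\noindent{\bf Phase 1 (lifted metric computation):}
By binary search, find an integer $\lambda\ge0$ for which (\ref{lp}) is feasible, and such that either $\lambda=0$ or (\ref{lp}) is infeasible for $\lambda-1$. Fix a solution. By Lemma~\ref{lem:lp}, $\lambda\le\OPT$.

\smallskip
\noindent{\bf Phase 2 (recursive layered clustering):}
Each node $v$ has an integer weight $\omega(v)$, initially $1$. The weights are global variables, and $\omega(X)$ denotes the current total weight of a set $X$. The output is $\Split(V,\emptyset)$, described in Algorithm~\ref{alg}.

The call $\Split(R,\alpha)$ divides $R$ into clusters of $d_\alpha$-diameter at most $\rho$. To split a cluster $C$, it conditions on the separation of a distant pair and grows a ball $A$ around one end of the pair. It then clusters a layer $Z$ around $A$ recursively, and assigns each cluster of $Z$ as a whole to one side of the cut.

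\begin{algorithm}[t]
\caption{$\Split(R,\alpha)$}\label{alg}
\begin{algorithmic}[1]
\STATE $\cC\leftarrow\{R\}$, or $\cC\leftarrow\emptyset$ if $R$ is empty.
\WHILE{some $C\in\cC$ contains a pair $e=\{s,t\}$ with $d_\alpha(e)>\rho$}
\STATE write $\Ball(x,\theta)=\{v\in C:d_{\alpha e}(x,v)<\theta\}$, and name the ends of $e$ so that $\omega(\Ball(s,1/2))\le\omega(C)/2$.
\STATE choose $\theta\in\{3\rho,6\rho,\ldots,3L\rho\}$ so that $A=\Ball(s,\theta)$ and $Z=\Ball(s,\theta+3\rho)\setminus A$ satisfy
$\displaystyle\ \omega(Z)\le\frac{\omega(A)}{8\beta\ell}\left\lfloor\log\frac{\omega(C)}{\omega(A)}\right\rfloor$.
\STATE $\omega(v)\leftarrow\beta\cdot\omega(v)$ for every $v\in Z$.
\STATE $\cZ\leftarrow\Split(Z,\alpha e)$.
\STATE let $A'$ be the union of $A$ and all clusters of $\cZ$ that meet $\Ball(s,\theta+\rho)$.
\STATE replace $C$ in $\cC$ by $A'$ and $C\setminus A'$.
\ENDWHILE
\STATE Return $\cC$.
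\end{algorithmic}
\end{algorithm}

The first lemma shows that a light layer exists. It is proved in Appendix~\ref{app:radius}.

\begin{lemma}\label{lem:radius}
If $d_{\alpha e}(s,t)=1$ and $\omega(C)\le2n$, then lines 3 and 4 can be carried out.
\end{lemma}

\noindent Call $\Split(R,\alpha)$ \emph{legal} if $|\alpha|\le r$, $p_\alpha>0$, and at the start of the call $\omega(R)\le2n$ and $\omega(v)\ge\beta^{|\alpha|}$ for all $v\in R$. The initial call is legal. The following lemma is the main step of the analysis, and it is proved in Appendix~\ref{app:weight}.

\begin{lemma}\label{lem:weight}
A legal call $\Split(R,\alpha)$ is well defined, makes only legal recursive calls, and terminates. During the call, including all its descendants, $\omega(R)$ grows by a factor of at most $2$.
\end{lemma}

\noindent The last lemma identifies the call that pays for a cut edge. It is proved in Appendix~\ref{app:long}.

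\begin{lemma}\label{lem:long}
If the output of a legal call separates $u$ and $v$, then this call or one of its descendants is a call $\Split(R',\alpha')$ with $u,v\in R'$ and $d_{\alpha'}(u,v)>\rho^2$.
\end{lemma}

\noindent We can now prove the main result.

\begin{proof}[of Theorem~\ref{thm:main}]
Let $\cC$ be the output, and fix a node $u$. We consider the two types of misclassified edges at $u$.

A misclassified $-$ edge $(u,v)$ lies inside a cluster. Hence $1-d_\emptyset(u,v)\ge1-\rho\ge\rho^2$, and the edge contributes at least $\rho^2c_{u,v}$ to $D_{d_\emptyset}(u)$. By Lemma~\ref{lem:long}, a misclassified $+$ edge $(u,v)$ contributes at least $\rho^2c_{u,v}$ to $D_{d_\alpha}(u)$ for some call $\Split(R,\alpha)$ with $u\in R$. Therefore
\begin{equation}\label{eq:charge}
\dis_{\cC}(u)\le\rho^{-2}\sum_{\text{calls }(R,\alpha):\,u\in R}D_{d_\alpha}(u).
\end{equation}
Each term of the sum is at most $\lambda$, since $d_\alpha\in P$.

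Let $N(u)$ be the number of calls containing $u$, other than the initial one. The weight of $u$ is multiplied by $\beta$ once for each of these calls, so its final value is $\beta^{N(u)}$. By Lemma~\ref{lem:weight} the final total weight is at most $2n\le\beta^r$. Thus $N(u)\le r$, and
\[ \dis_{\cC}(u)\le(r+1)\rho^{-2}\lambda=O\big(r\,\beta^2\log^2n\,(\log\log n)^2\big)\cdot\OPT. \]
Since $\beta\le4n^{1/r}$, this is the claimed ratio. At most $1+rn$ calls have a nonempty set $R$, and each performs fewer than $n$ iterations. The running time is therefore $n^{O(r)}$. The two special cases follow by taking $r>2/\varepsilon$ constant, and by taking $r=\ell$, for which $\beta=2$.

For the three cut problems, add to $P$ the constraint $d(s,t)=1$ for every pair $s,t$ that must be separated. The clusters have $d_\emptyset$-diameter less than $1$, so they separate these pairs. For \MMST{} and \MMMW, finally merge all clusters without a terminal into the cluster of one terminal. This cuts no new edge.\qed
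\end{proof}

\subsection{Min Local Disagreements with the $\ell_q$ Norm}
For finite $q$, the sum in (\ref{eq:charge}) combines different conditioned metrics at different nodes. It is then no longer enough that each metric is cheap on its own. We add variables that record each node's share of the objective, and we give larger initial weights to nodes with larger shares. Algorithm~\ref{alg} is unchanged. The details, which prove Theorem~\ref{thm:lq}, are in Appendix~\ref{app:lq}.

\section{Hardness of Local Guarantees}\label{sec:hard}
Fix a \LC{} instance and an integer $K\ge2$. Order each $\Sigma_v$, $v\in W$, arbitrarily. For each edge $f=(u,v)$, choose an order on $\Sigma_u$ in which every set $\pi_f^{-1}(b)$ is an interval. So a vertex of $W$ has one order, and a vertex of $U$ has one order per incident edge. A set of labels is \emph{simple} in an order if it is a union of at most $K$ intervals. A set of at most $K$ labels, including the empty set, is simple in every order.

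To \emph{tie} two nodes means to give them $2K+1$ new common neighbors. We build an unweighted graph $H$ as follows.
\begin{enumerate}
\item Create terminals $s$ and $t$. Create a node $[x,T]$ for every $x\in U\cup W$ and every $T\subseteq\Sigma_x$ that is simple in some order of $x$.
\item Tie $s$ to every $[x,\emptyset]$. Tie $t$ to $[v,\Sigma_v]$ for every $v\in W$.
\item For every edge $f=(u,v)$ and every $T\subseteq\Sigma_v$ with $|T|\le K$, tie $[v,T]$ to $[u,\pi_f^{-1}(T)]$.
\item A \emph{test} at $x$ is a tuple $(T;T_0,\ldots,T_K)$ of subsets of $\Sigma_x$, all simple in one order of $x$, whose symmetric differences $T\triangle T_i$ are pairwise disjoint. For every test create a new star with $K+1$ leaves. Tie its center to $[x,T]$ and its $i$th leaf to $[x,T_i]$.
\end{enumerate}
There are at most $2|F|$ orders, each with at most $(M+1)^{2K}$ simple sets. So $H$ has $n\le|F|\cdot M^{O(K^2)}$ nodes, and it can be built in time polynomial in this bound. The following lemma is proved in Appendix~\ref{app:hard}.

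\begin{lemma}\label{lem:hard}
If the \LC{} instance has value $1$, then $H$ has an $s$--$t$ cut of value at most $1$. If $H$ has an $s$--$t$ cut of value at most $K$, then the \LC{} instance has value at least $K^{-3}$.
\end{lemma}

\begin{proof}[of Theorem~\ref{thm:hard}]
Apply Theorem~\ref{thm:pcp} with $\delta=1/(2K^3)$. By Lemma~\ref{lem:hard}, satisfiable formulas give graphs of value at most $1$, and unsatisfiable formulas give graphs of value greater than $K$.

For the first statement use (a) with $K=\lfloor(\log N)^{c_0}\rfloor$, where the constant $c_0>0$ is small enough that $K^2\log M=O(\log N)$. The reduction takes polynomial time, and $K\ge(\log n)^{c_0/2}$ for large $N$.

For the second statement use (b) with $K=\lceil\log N\rceil$. Then $\log n=O(K^2\log K)$, so $K=\Omega(\sqrt{\log n/\log\log n})$. The reduction takes quasi-polynomial time.

For \MMD, label all edges of $H$ with $+$ and add a $-$ edge $(s,t)$ of weight $K+1$. An $s$--$t$ cut is a clustering of the same value. Conversely, a clustering of value at most $K$ separates $s$ from $t$, and the cluster of $s$ defines a cut of value at most $K$.\qed
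\end{proof}

\appendix
\section{Proof of Lemma~\ref{lem:lp}}\label{app:lp}
\begin{proof}
Let $d\in P$ be the $0/1$ metric of a clustering. For $\alpha=(e_1,\ldots,e_j)$ set $p_\alpha=\prod_i d(e_i)$ and $y_\alpha=p_\alpha d$. Since $d(e)^2=d(e)\le1$, these values satisfy (\ref{lp}).

Now take any solution, and $\alpha,e$ as in the statement. Then $p_{\alpha e}=y_\alpha(e)=p_\alpha d_\alpha(e)>0$ and $d_{\alpha e}(e)=y_{\alpha e}(e)/p_{\alpha e}=1$. Moreover,
\[ d_\alpha(e)\cdot d_{\alpha e}=y_{\alpha e}/p_\alpha\le y_\alpha/p_\alpha=d_\alpha. \tag*{\qed} \]
\end{proof}

\section{Proof of Lemma~\ref{lem:radius}}\label{app:radius}
\begin{proof}
As $d_{\alpha e}(s,t)=1$, the sets $\Ball(s,1/2)$ and $\Ball(t,1/2)$ are disjoint. One of them has weight at most $\omega(C)/2$, which settles line 3.

For $i=1,\ldots,L+1$ let $a_i=\omega(\Ball(s,3i\rho))$ and $x_i=\log(\omega(C)/a_i)$. Since $3(L+1)\rho=1/2$, we have $1\le a_i\le\omega(C)/2$. Hence $1\le x_i\le\ell$.

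Put $\eta=1/(16\beta\ell)$. If the radius $3i\rho$ violates the condition of line 4, then
\[ a_{i+1}-a_i>2\eta a_i\lfloor x_i\rfloor\ge\eta a_ix_i. \]
We have $\eta x_i\le1$, and $\log(1+y)\ge y$ for $y\in[0,1]$. It follows that $x_{i+1}<(1-\eta)x_i$. If all $L$ radii violated the condition, we would get
\[ 1\le x_{L+1}<\ell\exp(-\eta L)=\ell\exp(-\lceil\log\ell\rceil)\le1, \]
a contradiction.\qed
\end{proof}

\section{Proof of Lemma~\ref{lem:weight}}\label{app:weight}
\begin{proof}
We use induction on $|R|$. If $|R|\le1$, the loop is not entered and there is nothing to prove. Let $|R|\ge2$. Legality gives $2\beta^{|\alpha|}\le\omega(R)\le2n\le\beta^r$, so $|\alpha|<r$. Hence Lemma~\ref{lem:lp} applies to every pair selected in line 2.

Let $w_0\le2n$ be the initial weight of $R$, let $\gamma=1/\ell$, and define the potential
\[ \Phi=\sum_{C\in\cC}\omega(C)^{1+\gamma}. \]
We show that each iteration is well defined and does not increase $\Phi$. Consider an iteration, and assume this for the earlier ones. Then $\Phi\le w_0^{1+\gamma}$, so the selected cluster has weight $w=\omega(C)\le w_0\le2n$. By Lemma~\ref{lem:radius}, lines 3 and 4 can be carried out. With the weights as they are in line 4, put
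\[ a=\omega(A),\qquad x=\log(w/a)\in[1,\ell],\qquad h=a\gamma x/4\le a/4. \]
The choice of $\theta$ gives $2\beta\,\omega(Z)\le h$.

After line 5, the set $Z$ has weight at most $h/2\le2n$, and each of its nodes has weight at least $\beta^{|\alpha|+1}$. So the recursive call is legal. Since $s\notin Z$, we have $|Z|<|R|$ and the induction hypothesis applies. When the recursive call returns, $Z$ has weight at most $h$, and no weight outside $Z$ has changed.

Let $a'$ and $b'$ be the weights of $A'$ and $C\setminus A'$ at the end of the iteration. Then
\[ a\le a'\le a+h,\qquad b'\le w-a+h\le w,\qquad a'+b'\le w+h. \]
Because $a/w\le1/2$, we have $a'/w\le\frac54\cdot a/w\le\sqrt{a/w}=2^{-x/2}$. Using $2^{-y}\le1-y/2$ for $y\in[0,1]$, we get $(a'/w)^\gamma\le1-\gamma x/4$. Therefore
\[ \frac{(a')^{1+\gamma}+(b')^{1+\gamma}}{w^\gamma}\le a'\Big(1-\frac{\gamma x}4\Big)+b'\le w+h-\frac{a\gamma x}4=w. \]
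The other clusters of $\cC$ keep their weights, so $\Phi$ does not increase.

Both new clusters are nonempty, since $s\in A$ and $t\notin\Ball(s,1/2)\supseteq A'$. So there are fewer than $|R|$ iterations. Every cluster has weight at least $1$, and hence at termination
\[ \omega(R)\le\Phi\le w_0^{1+\gamma}\le(2n)^{1/\ell}w_0\le2w_0. \tag*{\qed} \]
\end{proof}

\section{Proof of Lemma~\ref{lem:long}}\label{app:long}
\begin{proof}
Let the call be $\Split(R,\alpha)$, and use induction on $|R|$. Consider the iteration that first separates the two nodes, say with $u\in A'$ and $v\in C\setminus A'$. If both lie in $Z$, then they lie in different clusters of $\cZ$, and we apply the induction hypothesis to $\Split(Z,\alpha e)$.

Otherwise, write $\varphi(\cdot)=d_{\alpha e}(s,\cdot)$. The clusters of $\cZ$ have $d_{\alpha e}$-diameter at most $\rho$, by the stopping rule of the recursive call. So line 7 ensures that
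\[ \Ball(s,\theta+\rho)\subseteq A'\subseteq\Ball(s,\theta+2\rho). \]
If $u\notin Z$, then $\varphi(u)<\theta$ and $\varphi(v)\ge\theta+\rho$. If $v\notin Z$, then $\varphi(u)<\theta+2\rho$ and $\varphi(v)\ge\theta+3\rho$. In both cases $d_{\alpha e}(u,v)\ge\varphi(v)-\varphi(u)>\rho$. Lemma~\ref{lem:lp} now gives
\[ d_\alpha(u,v)\ge d_\alpha(e)\cdot d_{\alpha e}(u,v)>\rho^2, \]
so the call $\Split(R,\alpha)$ itself has the required property.\qed
\end{proof}

\section{Proof of Theorem~\ref{thm:lq}}\label{app:lq}
\begin{proof}
Replace $P$ by the polytope of pairs $(d,z)$, where $d\in P$ and $z\in\mathbb{R}_{\ge0}^V$ satisfy
\[ \sum_uz(u)\le1,\qquad \lambda z(u)\ge2^{-\lceil j(q-1)\rceil}\big(D_d(u)-2^{-j}\lambda\big)\quad\text{for }u\in V,\ 1\le j\le\ell. \]
A clustering whose $\ell_q$ value is at most $\lambda$ gives a point of this polytope. Indeed, take $z(u)=(D_d(u)/\lambda)^q$, or $z=0$ if $\lambda=0$, and note that $\xi^q\ge2^{-j(q-1)}\xi$ whenever $\xi\ge2^{-j}$.

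Conversely, every point of the polytope satisfies
\begin{equation}\label{eq:z}
D_d(u)\le\lambda\big(8z(u)^{1/q}+1/n\big).
\end{equation}
This is clear for $\lambda=0$. Otherwise let $\xi=D_d(u)/\lambda\le1$. If $\xi<2^{1-\ell}$, then $\xi\le1/n$. If not, there is $j\in\{1,\ldots,\ell\}$ with $\xi/4<2^{-j}\le\xi/2$. The corresponding constraint gives $z(u)\ge2^{-jq}/2\ge(\xi/4)^q/2$, so $\xi\le8z(u)^{1/q}$.

Form (\ref{lp}) from the new polytope, so that each $y_\alpha$ now has $z$-coordinates as well. Write $y_\alpha/p_\alpha=(d_\alpha,z_\alpha)$. The proof of Lemma~\ref{lem:lp} is unchanged, and it also yields $d_\alpha(e)\cdot z_{\alpha e}\le z_\alpha$. Phase 1 returns $\lambda\le\lceil\OPT\rceil\le2\,\OPT$, because $\OPT$ is either $0$ or at least $1$.

Put $z=z_\emptyset$, and run Phase 2 with the initial weights $\omega(u)=1+\lfloor nz(u)\rfloor$. Their sum is at most $2n$, so the initial call is legal and (\ref{eq:charge}) holds. Define $N(u)$ as before. By Lemma~\ref{lem:weight} the final total weight is at most $4n\le\beta^{r+1}$. As the initial weight of $u$ is at least $\max\{1,nz(u)\}$, we obtain
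\[ N(u)\le r+1,\qquad\sum_uz(u)\beta^{N(u)}\le4. \]
Let $\Gamma=1/(\beta\rho)$, so that $1\le\Gamma=O(\log n\log\log n)$. Then $\sum_uz(u)\rho^{-N(u)}\le4\Gamma^{r+1}$.

If a call $\Split(R,\alpha)$ contains $u$, then so do all its ancestors, and hence $|\alpha|\le N(u)$. Each conditioning is on a pair at distance greater than $\rho$, so $z_\alpha(u)\le\rho^{-N(u)}z(u)$. Combining this with (\ref{eq:charge}) and (\ref{eq:z}),
\[ \dis_{\cC}(u)\le(r+2)\rho^{-2}\lambda\Big(8\big(z(u)\rho^{-N(u)}\big)^{1/q}+1/n\Big). \]
Taking $\ell_q$ norms gives
\[ \|\dis_{\cC}(V)\|_q\le(r+2)\rho^{-2}\lambda\Big(8\big(4\Gamma^{r+1}\big)^{1/q}+1\Big). \]
For constant $r$ the right side is at most $n^{2/r}(\log n)^{O(r)}\cdot\OPT$. Any constant $r>2/\varepsilon$ proves the theorem.\qed
\end{proof}

\section{Proof of Lemma~\ref{lem:hard}}\label{app:hard}
\begin{proof}
\noindent{\bf Completeness:}
Let $\sigma$ satisfy every edge. Put $[x,T]$ on the side of $t$ if $\sigma(x)\in T$, and on the side of $s$ otherwise. Put each center and leaf of a star with the node it is tied to. Every tied pair now lies on one side, and we put its $2K+1$ common neighbors there too. So only edges of stars are cut. The $i$th edge of the star of a test $(T;T_0,\ldots,T_K)$ at $x$ is cut exactly when $\sigma(x)\in T\triangle T_i$. This happens for at most one $i$. The stars are node-disjoint, so the cut edges form a matching.

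\smallskip
\noindent{\bf Soundness:}
Fix an $s$--$t$ cut of value at most $K$. Tied nodes lie on the same side. Otherwise each of their $2K+1$ common neighbors would have a cut edge to one of them, and one of the two would have more than $K$ cut edges.

Call $T\subseteq\Sigma_x$ \emph{positive} if the node $[x,T]$ exists and lies on the side of $t$. The empty set is not positive. The center of a star cannot be cut from all its $K+1$ leaves. Hence
\begin{itemize}
\item[$(*)$] in every test $(T;T_0,\ldots,T_K)$, some $T_i$ lies on the same side as $T$.
\end{itemize}

We first claim that every positive set contains a positive set of size at most $K$. Fix an order in which the given set is simple. Among its positive subsets that are simple in this order, let $T$ be minimal under inclusion. If $|T|>K$, then $T$ can be partitioned into exactly $K+1$ nonempty intervals $I_0,\ldots,I_K$. Each $T\setminus I_i$ is simple, so $(T;T\setminus I_0,\ldots,T\setminus I_K)$ is a test. By $(*)$ some $T\setminus I_i$ is positive, contradicting minimality. This proves the claim.

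For $v\in W$ the set $\Sigma_v$ is positive. By the claim, there is a positive set $B_v\subseteq\Sigma_v$ with $1\le|B_v|\le K$.

For $u\in U$, take a maximal family of pairwise disjoint positive subsets of $\Sigma_u$, each of size at most $K$. The family has at most $K$ members, since $K+1$ of them would form a test $(\emptyset;T_0,\ldots,T_K)$ violating $(*)$. Its union $B_u$ therefore has size at most $K^2$. By maximality, $B_u$ meets every positive set of size at most $K$. By the claim, it then meets every positive subset of $\Sigma_u$.

Now let $f=(u,v)$ be an edge. The node $[u,\pi_f^{-1}(B_v)]$ is tied to $[v,B_v]$, so $\pi_f^{-1}(B_v)$ is positive and meets $B_u$. In particular, every $B_u$ is nonempty. Label each vertex $x$ independently with a uniformly random element of $B_x$. Each edge is satisfied with probability at least $1/(|B_u||B_v|)\ge K^{-3}$. Some labeling therefore satisfies at least a $K^{-3}$ fraction of the edges.\qed
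\end{proof}

\end{document}
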